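\documentclass[11pt]{amsart}
\usepackage{fullpage,amssymb,hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cN}{\mathcal{N}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cY}{\mathcal{Y}}
\newcommand{\bsl}{\backslash}
\newcommand{\lb}{[\![}
\newcommand{\rb}{]\!]}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PSL}{PSL}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\OD}{OD}
\DeclareMathOperator{\Lim}{Lim}
\DeclareMathOperator*{\Res}{Res}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

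\title{Simultaneous non-vanishing of three Rankin-Selberg convolutions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $f_1,f_2,f_3$ be distinct holomorphic Hecke cusp forms for $\SL_2(\Z)$.
We prove unconditionally that $L(1/2,f_1\times u_j)$, $L(1/2,f_2\times u_j)$ and $L(1/2,f_3\times u_j)$
are simultaneously non-zero for a positive proportion of the Hecke-Maass cusp forms $u_j$.
The proof does not evaluate the mean value of this product of degree $12$.
It uses second moments with long twists, and mollifiers which make the three central values
more strongly correlated than they could be if one of them always vanished.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

This paper concerns the central values of the Rankin-Selberg convolutions of several fixed holomorphic cusp forms
with one varying Maass cusp form.
Hoffstein and Lee \cite{HL} showed that two such values are simultaneously non-zero infinitely often.
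We show that three are, and that this happens for a positive proportion of the spectrum.
We first set up the notation.

\subsection{The spectrum of $L^2(\SL_2(\Z)\bsl\HH)$}
Let $\Gamma=\SL_2(\Z)$, and let $\{u_j\}_{j\ge1}$ be an orthonormal basis of Hecke-Maass cusp forms for $\Gamma$,
with Laplace eigenvalues $\frac14+r_j^2$, $r_j>0$.
By Weyl's law, $\#\{j:r_j\le T\}\sim T^2/12$.
Put $\omega_j=2/L(1,\mathrm{sym}^2u_j)$. Luo \cite[Lemma~5]{Lu} proved that
\begin{equation}\label{e:Luo}
\sum_{r_j\le T}\omega_j^2\ll T^2 .
\end{equation}
We regard the $n$th Hecke eigenvalue $\lambda(n)$ as a real valued function on the spectrum.
Its value at the Eisenstein series $E_r=E(*,\frac12+ir)$ is $\sum_{ab=n}(a/b)^{ir}$.
For a function $P$ on the spectrum and a test function $\eta$, write
\[
\cK(P;\eta)=\sum_j\omega_j\eta(r_j)P(u_j)+\frac1\pi\int_\R\frac{\eta(r)P(E_r)}{|\zeta(1+2ir)|^2}\,dr,
\qquad d\mu(r)=\frac{r\tanh(\pi r)}{\pi^2}\,dr .
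\]

\subsection{The object of study: Twisted moments of Rankin-Selberg convolutions}
Let $f$ be a normalized holomorphic Hecke cusp form for $\Gamma$ of weight $k\ge 12$,
with Hecke eigenvalues $\lambda_f(n)$, so that $|\lambda_f(n)|\le\tau(n)$. For $u=u_j$ or $E_r$, set
\[
L_f(s)=L(\tfrac12+s,f\times u)=\zeta(1+2s)\sum_{n\ge1}\frac{\lambda_f(n)\lambda(n)}{n^{1/2+s}},\qquad L_f=L_f(0).
\]
The central value $L_f$ is real. The function $L_f(s)$ is entire, and $\gamma_f(s,r)L_f(s)$ is even in $s$,
where $r$ is the spectral parameter of $u$ and
\[
\gamma_f(s,r)=(2\pi)^{-2s}\,\frac{\Gamma(\frac k2+s+ir)\Gamma(\frac k2+s-ir)}{\Gamma(\frac k2+ir)\Gamma(\frac k2-ir)} .
\]

Fix $0<\delta\le\frac1{100}$. Let $T$ be large and $\Delta=T^{1-\delta}$. Our test function is
\[
h(r)=\Big(e^{-((r-T)/\Delta)^2}+e^{-((r+T)/\Delta)^2}\Big)\prod_{n=0}^4\frac{r^2+(n+\frac12)^2}{T^2},
\]
and we average over the cusp forms by
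\[
\cA[P]=\frac1{H_0}\sum_j\omega_jh(r_j)P(u_j),\qquad H_0=\int_\R h\,d\mu\asymp T\Delta .
\]
For two forms $f,g$, possibly equal and of any weights, put
\[
H_g(w)=\frac1{H_0}\int_\R h(r)\gamma_g(w,r)\,d\mu(r),\qquad
H_{f,g}(s,w)=\frac{e^{s^2}}{H_0}\int_\R h(r)\gamma_f(s,r)\gamma_g(w,r)\,d\mu(r),
\]
\begin{equation}\label{e:Z}
Z_\ell(s,w)=\sum_{de=\ell}\ \sum_{m\ge1}\frac{\lambda_f(dm)\lambda_g(em)}{(dm)^{1/2+s}(em)^{1/2+w}} .
\end{equation}
The last series is continued meromorphically in \S\ref{ss:M}. The main term of $\cA[\lambda(\ell)L_fL_g]$ will be
\[
\cM(\ell)=4\Res_{s=0}\ \Res_{w=0}\ \frac{\zeta(1+2s)\zeta(1+2w)}{sw}\,H_{f,g}(s,w)Z_\ell(s,w).
\]

Throughout, $\epsilon>0$ is arbitrarily small, $A$ is arbitrarily large, and $C$ is an absolute constant.
All three may change from line to line.
Implied constants may depend on the holomorphic forms, on $\delta$, $\epsilon$, $A$, and on the order of any derivative taken.

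\subsection{Statement of results}
Our main theorem is the following.

\begin{theorem}\label{thm:main}
There is an absolute constant $c>0$ with the following property.
Let $f_1,f_2,f_3$ be distinct normalized holomorphic Hecke cusp forms for $\SL_2(\Z)$, of any weights.
Then for all sufficiently large $T$,
\[
\#\big\{j:\ r_j\le T,\ \ L(\tfrac12,f_1\times u_j)\,L(\tfrac12,f_2\times u_j)\,L(\tfrac12,f_3\times u_j)\ne0\big\}\ge cT^2 .
\]
\end{theorem}

The analytic input is a formula for the twisted second moment, on average over the twist.

\begin{theorem}\label{thm:second}
For any $f$, $g$ as above and $1\le Q\le T$,
\[
\sum_{\ell\le Q}\frac1{\sqrt\ell}\,\big|\cA[\lambda(\ell)L_fL_g]-\cM(\ell)\big|
\ll T^{C\delta}\bigg(\Big(\frac{Q^{47}}{T^{40}}\Big)^{5/256}+\Big(\frac QT\Big)^{1/2}\bigg).
\]
\end{theorem}

\begin{remark}
Theorem~\ref{thm:second} allows mollifiers of length $T^{2\theta}$ for any $\theta<\frac{10}{47}$.
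Applying the Kim-Sarnak bound directly in \S\ref{s:OD} would give only $\theta<\frac{25}{128}$,
for which the calculation in \S\ref{ss:final} fails.
We have not computed $c$, and we treat level one only.
\end{remark}

\subsection{Comparison with earlier work}
For two newforms of the same weight and any level, \cite{HL} produces one $u_j$ with both central values non-zero
in each spectral window of length $T^{1/3+\epsilon}$.
Li \cite{Li} and Khan \cite{Kh} proved non-vanishing for another product of degree $8$,
that of a $\GL(3)\times\GL(2)$ and a $\GL(2)$ $L$-function.
These results do not give a positive proportion.
For a single Rankin-Selberg convolution, a positive proportion of non-zero central values was obtained by
Kowalski, Michel and VanderKam \cite{KMV} in the level aspect, and recently by Wang and Wang \cite{WW} in the weight aspect.
The mollifier in \cite{WW} corresponds to $\theta<\frac{25}{174}$.

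Positive proportions for three factors are known in smaller degree.
Michel and VanderKam \cite{MV} treated three twists of a $\GL(2)$ $L$-function,
and Zacharias \cite{Za} treated three Dirichlet $L$-functions.
Both papers evaluate the mean value of the triple product.
In our case that mean value is the cuspidal analogue of the sixth moment of $L(\frac12,u_j)$,
and we know of no asymptotic formula for it.
To our knowledge it was not known that the product in Theorem~\ref{thm:main} is non-zero for infinitely many $j$.

\subsection{An outline of the paper}
The starting point is elementary. If one of three real numbers $Y_1,Y_2,Y_3$ is zero, then
\begin{equation}\label{e:elementary}
(Y_1+Y_2+Y_3)^2\le2\big((Y_1-Y_2)^2+(Y_2-Y_3)^2+(Y_3-Y_1)^2\big).
\end{equation}
We take for these numbers the mollified values $L_fM_f$, and show that \eqref{e:elementary} fails on average.
This needs only second moments.
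The usual choice $M_f\approx L_f^{-1}$ is not good enough, even under Selberg's eigenvalue conjecture
(Remark~\ref{rem:tilt}). We use instead
\[
M_f\approx L_f^{-1}\,(L_{f_1}L_{f_2}L_{f_3})^{2/5}.
\]
The common factor gives more weight to forms for which all three values are large.
It is a resonator in the sense of Soundararajan \cite{So2}; resonators and mollifiers are also used together in \cite{BFKMMS}.
To get a positive proportion, we replace the sum on the left of \eqref{e:elementary}
by a Dirichlet polynomial which is short enough to have a bounded fourth moment.

In \S\ref{s:first} we build the second moment from an exact formula for the first moment.
This is the plan of \cite{HL}, except that the second $L$-value is inserted through its approximate functional equation,
as in \cite{BF}. The result is the main term $\cM(\ell)$ and an off-diagonal term $\OD(\ell)$.

In \S\ref{s:OD} we bound $\OD(\ell)$.
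We write shifted convolution sums as matrix coefficients on $\Gamma_0(q)\bsl\PSL_2(\R)$,
using the Kirillov model as Blomer and Harcos do \cite{BH}, and thickening a horocycle as in \cite{Ve}.
Exceptional eigenvalues are the obstacle, and the idea of weakening them by averaging over the level is due to
Deshouillers and Iwaniec \cite{DI}. Lemma~\ref{lem:density} does this for triple products.
Its proof regroups a product of four cusp forms, in the manner of Bernstein and Reznikov \cite{BR}.

In \S\ref{s:moll} we define the mollifiers and evaluate the mollified moments.
The Euler products are handled by the Fourier method used for sieve weights in \cite{Po}.
Both theorems are proved in \S\ref{s:proofs}.

\section{Construction of the twisted second moment from the first moment}\label{s:first}

\subsection{The formula for first moments}
Call $\eta$ \emph{admissible} if $\eta=hv$, where $v$ is even and holomorphic in $|\Im r|\le5$,
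and satisfies there $v^{(n)}(r)\ll(1+|r|)^{-n}(1+|r|/T)^{c_0}$ for all $n\ge0$ and some fixed $c_0$.
The Kuznetsov formula \cite[Theorem~2.2]{Mo} states that
\begin{equation}\label{e:Kuz}
\cK(\lambda(m)\lambda(n);\eta)=\delta_{m,n}\int_\R\eta\,d\mu+\sum_{c\ge1}\frac{S(m,n;c)}c\,\cB\Big(\frac{4\pi\sqrt{mn}}c\Big),
\quad \cB(x)=\frac{2i}\pi\int_\R\frac{r\eta(r)J_{2ir}(x)}{\cosh(\pi r)}\,dr .
\end{equation}

\begin{lemma}\label{lem:Bessel}
Let $\eta$ be admissible. Then $\cB(x)=x^{-1/2}\sum_\pm e^{\pm ix}U_\pm(x)$, where
$(x\partial_x)^nU_\pm(x)$ is $O(T^{2+n\delta})$ for all $x>0$, and is $O(T^{-A})$ for $x\le T^{2-3\delta}$.
For $x\le2$ we have $x^n\cB^{(n)}(x)\ll T^{-A}x^9$.
\end{lemma}

\begin{proof}
The Mehler-Sonine integral \cite[\S6.21]{Wa} gives the stated decomposition with
\[
U_\pm(x)=\frac{x^{1/2}}{\pi^2}\int_\R e^{\pm ix(\cosh\xi-1)}q(\xi)\,d\xi,\qquad
q(\xi)=\int_\R r\tanh(\pi r)\eta(r)e^{2ir\xi}\,dr .
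\]
By admissibility,
\begin{equation}\label{e:q}
q(\xi)=T\Delta\sum_\pm e^{\pm2iT\xi}q_\pm(\Delta\xi),
\end{equation}
with $q_\pm$ in a bounded subset of the Schwartz space.
Integration by parts shows that applying $x\partial_x$ to $U_\pm$ replaces $q$ by $\frac12q-(q\tanh\frac\xi2)'$.
This is $T^\delta$ times a function of the shape \eqref{e:q}, so it suffices to treat $n=0$.
The second derivative test gives $U_\pm\ll\|q\|_\infty+\|q'\|_1\ll T^2$.
If $x\le T^{2-3\delta}$, we restrict smoothly to $|\xi|\ll T^{2\delta-1}$, at a cost of $O(T^{-A})$.
There the phase $\pm x(\cosh\xi-1)\pm2T\xi$ has first derivative $\asymp T$ and higher derivatives $O(x)$.
So each integration by parts saves $T^\delta$.

For $x\le2$, move the integral in \eqref{e:Kuz} to $\Im r=-5$. The zeros of $h$ cancel the poles,
and the power series of $J_{2ir}$ gives $x^n\cB^{(n)}(x)\ll T^{n+2}x^{10}$.
A weighted geometric mean of this and the bound $T^{-A}x^{-1/2}$ just proved gives the last claim.
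\end{proof}

The next formula is a version of the first moment formula of Hoffstein, Lee and Nastasescu \cite{HLN}.
We include a proof because we need the bounds for the kernel.

\begin{proposition}\label{prop:first}
Let $\eta$ be admissible and let $g$ have weight $k$. Then
\begin{multline}\label{e:first}
\cK(\lambda(n)L_g;\eta)=\frac{2\lambda_g(n)}{\sqrt n}\Res_{w=0}\frac{\zeta(1+2w)}{w\,n^w}\int_\R\eta(r)\gamma_g(w,r)\,d\mu(r)\\
+\frac{i^k}{\sqrt n}\sum_{m\ne n}\lambda_g(m)\tau(|m-n|)\Psi\Big(\frac mn\Big),
\end{multline}
where $\Psi$ depends linearly on $\eta$, does not depend on $n$, and satisfies
\begin{align}
\Psi(y)&\ll T^{-A}(1+y)^{-2}&&\text{if }|y-1|\ge T^{5\delta-2},\label{e:Psi1}\\
(y-1)^l\Psi^{(l)}(y)&\ll T^{2+l\delta}\log(T/|y-1|)&&\text{if }0<|y-1|\le\tfrac12 .\label{e:Psi2}
\end{align}
\end{proposition}

\begin{proof}
By a smooth partition of unity write $\cB=\sum_X\cB_X$, with $X\in2^\Z$ and $\cB_X$ supported in $[X/2,2X]$.
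For $-\frac14\le\Re w\le3$, put
\[
\Psi_{w,X}(y)=\int_0^\infty\cB_X(x)J_{k-1}(x\sqrt y)\,x^{-2w}\,dx,\qquad\Psi_w=\sum_X\Psi_{w,X},\qquad\Psi=\Psi_0 .
\]
We have $J_{k-1}(x)=\sum_\pm e^{\pm ix}j_\pm(x)$ with $x^lj_\pm^{(l)}(x)\ll(1+x)^{-1/2}$.
By Lemma~\ref{lem:Bessel} and integration by parts, locally uniformly in $w$,
\[
\Psi_{w,X}(y)\ll
\begin{cases}
T^{-A}X^{10-2\Re w}(1+X\sqrt y)^{-A}&\text{if }X\le1,\\
T^2X^{1/2-2\Re w}(1+X\sqrt y)^{-1/2}\big(1+T^{-\delta}X|\sqrt y-1|\big)^{-A}&\text{if }X\ge2 .
\end{cases}
\]
In the second line $T^2$ may be replaced by $T^{-A}$ when $2X\le T^{2-3\delta}$.
For $y\asymp1$, each derivative in $y$ multiplies these bounds by $1+X$.
Summing over $X$ gives \eqref{e:Psi1} and \eqref{e:Psi2}.
It also shows that $\Psi_w(y)$ is holomorphic in $w$ when $y\ne1$, and is $O_T(y^{-2})$ as $y\to\infty$.

Now let $\Re w=2$. Insert the Dirichlet series into $\cK(\lambda(n)L_g(w);\eta)$, apply \eqref{e:Kuz},
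and open the Kloosterman sums. For each $X$ and $c$ apply the Voronoi formula
\[
\sum_m\lambda_g(m)e\Big(\frac{am}c\Big)\phi(m)
=\frac{2\pi i^k}c\sum_m\lambda_g(m)e\Big(-\frac{\bar am}c\Big)\int_0^\infty\phi(y)J_{k-1}\Big(\frac{4\pi\sqrt{my}}c\Big)dy .
\]
All sums converge absolutely. The sum over $a$ becomes the Ramanujan sum $S(m-n,0;c)$, and
$\zeta(1+2w)\sum_cS(b,0;c)c^{-1-2w}=\sigma_{-2w}(|b|)$, with the convention $\sigma_{-2w}(0)=\zeta(2w)$. Hence
\begin{multline}\label{e:firstw}
\cK(\lambda(n)L_g(w);\eta)=\frac{\lambda_g(n)\zeta(1+2w)}{n^{1/2+w}}\int_\R\eta\,d\mu\\
+\frac{i^k(4\pi)^{2w}}{n^{1/2-w}}\sum_{m\ge1}\lambda_g(m)\sigma_{-2w}(|m-n|)\Psi_w\Big(\frac mn\Big).
\end{multline}
The Weber-Schafheitlin integral \cite[\S13.41]{Wa} and the reflection formula give
\[
\int_0^\infty J_{2ir}(x)J_{k-1}(x)x^{-2w}\,dx
=-\frac{i^k\,\Gamma(2w)\sin(\pi(w+ir))}{2^{2w}\pi}\prod_\pm\frac{\Gamma(\frac k2-w\pm ir)}{\Gamma(\frac k2+w\pm ir)} .
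\]
Only the part which is odd in $r$ contributes to $\Psi_w(1)$.
By the functional equation of $\zeta$, the term $m=n$ in \eqref{e:firstw} is therefore
\[
\frac{\lambda_g(n)\zeta(1-2w)}{n^{1/2-w}}\int_\R\eta(r)\frac{\gamma_g(-w,r)}{\gamma_g(w,r)}\,d\mu(r).
\]
We may now continue to $w=0$.
With $\phi(w)=\zeta(1+2w)n^{-w}\gamma_g(w,r)$, the two polar terms combine into
$(\phi(w)+\phi(-w))/\gamma_g(w,r)$, which tends to $2\Res_{w=0}\phi(w)/w$.
\end{proof}

\subsection{Construction of second moments}
The approximate functional equation \cite[Theorem~5.3]{IK} holds on the whole spectrum, and reads
\[
L_f=\sum_{m\ge1}\frac{\lambda_f(m)\lambda(m)}{\sqrt m}V(m,r),\qquad
V(\xi,r)=\frac2{2\pi i}\int_{(2)}\zeta(1+2s)\gamma_f(s,r)\xi^{-s}e^{s^2}\frac{ds}s .
\]
Fix $\sigma>0$ and $l\ge0$. Moving to $\Re s=\sigma$ and using Stirling's formula, we see that
\begin{equation}\label{e:Vadm}
(\xi/T^2)^\sigma\,h(r)\,(\xi\partial_\xi)^lV(\xi,r)\quad\text{is admissible, uniformly in }\xi>0 .
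\end{equation}
Let $\Psi(y;\xi)$ be the kernel attached to $\eta(r)=h(r)V(\xi,r)$. By the Hecke relations,
\[
\lambda(\ell)L_f=\sum_{de=\ell}\sum_{m\ge1}\frac{\lambda_f(dm)}{\sqrt{dm}}\,\lambda(em)V(dm,r).
\]
We multiply by $L_g$ and apply \eqref{e:first} with $n=em$. This gives
\begin{equation}\label{e:second}
\cK(\lambda(\ell)L_fL_g;h)=H_0\,\cM_1(\ell)+\OD(\ell),
\end{equation}
where
\begin{align}
\cM_1(\ell)&=\frac4{2\pi i}\int_{(2)}\Res_{w=0}\frac{\zeta(1+2s)\zeta(1+2w)}{sw}H_{f,g}(s,w)Z_\ell(s,w)\,ds,\notag\\
\OD(\ell)&=\frac{i^k}{\sqrt\ell}\sum_{de=\ell}\sum_{m\ge1}\sum_{b\ne0}
\frac{\lambda_f(dm)\lambda_g(em+b)\tau(|b|)}m\,\Psi\Big(1+\frac b{em};dm\Big).\label{e:OD}
\end{align}
Here $k$ is the weight of $g$, and $\lambda_g(n)=0$ for $n\le0$.

\subsection{A description of $\cM_1(\ell)$}\label{ss:M}
Comparing Euler products, the sum over $m$ in \eqref{e:Z} equals
\[
d^{-1/2-s}e^{-1/2-w}\,\frac{L(1+s+w,f\times g)}{\zeta(2+2s+2w)}
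\]
times a product over $p\mid\ell$ which is holomorphic and $O(\ell^\epsilon)$ for $\Re(s+w)\ge-\frac13$.
After taking the residue in $w$, we move the $s$ line to $\Re s=-\frac14$. The only pole crossed is $s=0$.
On the new line $H_{f,g}(s,w)\ll T^{-1/2+2\epsilon}e^{-|s|}$ for $|w|=\epsilon$. Therefore
\begin{equation}\label{e:M1}
\cM_1(\ell)=\cM(\ell)+O(\ell^{-1/4}T^{-1/2+\epsilon})\qquad(\ell\le T).
\end{equation}

\section{Analysis of $\OD(\ell)$ and the shifted convolution sums}\label{s:OD}

Put $\vartheta=\frac7{64}$. This section is devoted to the following bound.

\begin{proposition}\label{prop:OD}
For $1\le Q\le T$ we have $\sum_{\ell\le Q}\ell^{-1/2}|\OD(\ell)|\ll T^{1+2\vartheta+C\delta}Q^{1-3\vartheta/4}$.
\end{proposition}

\subsection{Smooth vectors}\label{ss:vectors}
Let $G=\PSL_2(\R)$, which we identify with the matrices of positive determinant modulo scalars. Put
\[
n(x)=\begin{pmatrix}1&x\\0&1\end{pmatrix},\quad a(y)=\begin{pmatrix}y&0\\0&1\end{pmatrix},\quad
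\bar n(v)=\begin{pmatrix}1&0\\v&1\end{pmatrix},\quad
\kappa_\xi=\begin{pmatrix}\cos\xi&\sin\xi\\-\sin\xi&\cos\xi\end{pmatrix},
\]
and let $K$ be the group of the $\kappa_\xi$.
We use the Haar measure $y^{-2}dx\,dy\,dv$ in the coordinates $n(x)a(y)\bar n(v)$,
so $\Gamma_0(q)\bsl G$ has volume $O(q^{1+\epsilon})$.
The group acts on functions by right translation.
Let $X_+$, $X_0$, $X_-$ be the generators of $n(x)$, $a(e^x)$, $\bar n(x)$.
The Casimir operator $\Omega=X_0^2-X_0+X_+X_-$ acts on an irreducible representation $\pi$ by a scalar $\nu_\pi^2-\frac14$.
Let $\|\phi\|_{S^l}$ be the sum of the $L^2$-norms of the derivatives of $\phi$ of order at most $l$.
We use three known facts.

\begin{enumerate}
\item[(F1)] \cite[\S2]{BH}. Each smooth vector $\phi$ in the representation $\pi_f\subset L^2(\Gamma\bsl G)$ generated by $f$ has an expansion
\[
\phi(n(x)a(y))=\sum_{m\ge1}\frac{\lambda_f(m)}{\sqrt m}W_\phi(my)e(mx).
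\]
We have $\|\phi\|_\infty\ll\|\phi\|_{S^3}$ and $W_\phi(y)\ll\|\phi\|_{S^3}\min(y^{1/3},y^{-1/2})$.
Every $W\in C_c^\infty((0,\infty))$ occurs as some $W_\phi$.
For $W$ supported in a fixed compact set, $\|\phi\|_{S^l}\ll\|W\|_{C^{2l}}$.
\item[(F2)] \cite{CHH}. In a tempered unitary representation of $G$,
$\langle a(y)\phi,\phi'\rangle\ll y^{1/2-\epsilon}\|\phi\|_{S^1}\|\phi'\|_{S^1}$ for $0<y\le1$.
\item[(F3)] \cite{KS}. The space $L^2(\Gamma_0(q)\bsl G)$ is the orthogonal sum of the constants, a tempered representation,
and finitely many complementary series $\pi$ with $0<\nu_\pi\le\vartheta$.
\end{enumerate}

Take smooth vectors $\phi_1\in\pi_f$ and $\phi_2\in\pi_g$, and define a function on $\Gamma_0(q)\bsl G$ by
\[
\Phi_q(\mathsf g)=\overline{\phi_1(a(q)\mathsf g)}\,\phi_2(\mathsf g).
\]
Until the end of \S\ref{ss:shifted}, the notation $\ll_\phi$ allows a factor $(1+\|\phi_1\|_{S^C}+\|\phi_2\|_{S^C})^C$.
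By (F1), $\Phi_q$ and its first derivatives are $\ll_\phi1$ pointwise, so $\|\Phi_q\|_{S^1}\ll_\phi q^{1/2+\epsilon}$.

If $\Phi^{[n]}$ denotes the component of weight $2n$ of a vector $\Phi$, put
\begin{equation}\label{e:low}
\|\Phi\|_-^2=\sum_{n\in\Z}\frac{\|\Phi^{[n]}\|^2}{1+n^2}=\int_K\varpi(\kappa)\langle\kappa\Phi,\Phi\rangle\,d\kappa .
\end{equation}
Here $\varpi(\kappa_\xi)=\sum_n(1+n^2)^{-1}e^{2in\xi}$ is bounded.
Note that $|\langle\Phi,P\rangle|\ll\|\Phi\|_-\|P\|_{S^1}$.

\subsection{An upper bound on average over the level}
For $Z\le Q^{3/4}$, the next lemma gives on average the decay that Selberg's conjecture would give for each $q$.

\begin{lemma}\label{lem:density}
For $1\le Z\le Q$,
\[
\sum_{Q\le q\le2Q}\|a(1/Z)\Phi_q\|_-^2\ll_\phi Q^\epsilon\big(Q^2Z^{-1}+Q^{1/2}Z\big).
\]
\end{lemma}

\begin{proof}
Write $a=a(1/Z)$. For $\kappa\in K$ and $l=1,2$, define $\psi_l=(\kappa a\phi_l)\overline{a\phi_l}$,
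a rapidly decaying function on $\Gamma\bsl G$. Regrouping the four factors gives
\[
\langle\kappa a\Phi_q,a\Phi_q\rangle=\int_{\Gamma_0(q)\bsl G}\overline{\psi_1(a(q)\mathsf g)}\psi_2(\mathsf g)\,d\mathsf g
=\langle\psi_2,T_q^*\psi_1\rangle_{\Gamma\bsl G},
\]
where $T_q^*$ is the sum over $\Gamma\bsl\Gamma a(q)\Gamma$.
The Hecke operator $T_n=\sum_{qd^2=n}T_q^*$ has eigenvalues $\sqrt n\,\lambda_\pi(n)$.
Fix a non-negative $W\in C_c^\infty((0,\infty))$ with $W\ge1$ on $[1,2]$, and put $\cT=\sum_nW(n/Q)T_n$.
By \eqref{e:low} and positivity, the sum in the lemma is at most
\[
\sum_{q,d\ge1}W\Big(\frac{qd^2}Q\Big)\|a\Phi_q\|_-^2=\int_K\varpi(\kappa)\langle\psi_2,\cT\psi_1\rangle\,d\kappa .
\]
We expand the inner product in the spectrum of $L^2(\Gamma\bsl G)$.

\emph{The constants.} Here $\cT$ has eigenvalue $O(Q^2)$.
The matrix $a^{-1}\kappa_\xi a$ lies in $Ka(y)K$ with $y\asymp(1+Z|\sin\xi|)^{-2}$. By (F2),
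\[
\langle\psi_l,1\rangle=\langle a^{-1}\kappa_\xi a\phi_l,\phi_l\rangle\ll_\phi(1+Z|\sin\xi|)^{-1+\epsilon}.
\]
After integration over $K$ the contribution is $\ll_\phi Q^2/Z$.

\emph{The remaining spectrum.} On a cuspidal or Eisenstein representation $\pi$, the eigenvalue of $\cT$ is
\[
\frac1{2\pi i}\int_{(2)}\widetilde W(s+\tfrac12)Q^{s+1/2}L(s,\pi)\,ds,
\]
where $\widetilde W$ is the Mellin transform. Move to $\Re s=0$.
By the convexity bound the new integral is $O(Q^{1/2}(1+|\nu_\pi|)^{1+\epsilon})$.
Since $\mathrm{Ad}(a^{-1})$ has norm $O(Z)$, (F1) gives $\|\psi_l\|\ll_\phi1$ and $\|\Omega\psi_l\|\ll_\phi Z^2$. Also
\[
(1+|\nu|)^{1+\epsilon}\ll Z^{1+\epsilon}\big(1+Z^{-4}|\nu^2-\tfrac14|^2\big).
\]
By Cauchy-Schwarz and Parseval, these integrals contribute $\ll_\phi Q^{1/2}Z^{1+\epsilon}$.

\emph{The poles.} If $\pi$ is Eisenstein, then $L(s,\pi)=\zeta(s+ir)\zeta(s-ir)$, and we crossed poles at $s=1\pm ir$.
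The sum of the two residues is $O(Q^{3/2+\epsilon}(1+|r|)^{-A})$.
Let $E_n(*,s)$ be the Eisenstein series of weight $2n$. We claim that
\begin{equation}\label{e:Eis}
\int_K\sum_{n\in\Z}\big|\langle\psi_l,E_n(*,\tfrac12+ir)\rangle\big|^2\,d\kappa\ll_\phi(1+|r|)^CZ^{-1+\epsilon}.
\end{equation}
Given this, the poles contribute $\ll_\phi Q^{3/2+\epsilon}/Z$, and the lemma follows.

To prove \eqref{e:Eis}, take $l=1$, say.
Unfolding and continuing analytically, we find that $\langle\psi_1,E_n(*,\bar s)\rangle$ is a constant multiple of
$L(s,f\times f)/\zeta(2s)$ times the $n$th Fourier coefficient of
\[
\kappa'\longmapsto\int_0^\infty W_{\kappa'\kappa a\phi_1}(y)\overline{W_{\kappa'a\phi_1}(y)}\,y^{s-1}\frac{dy}y\qquad(\kappa'\in K).
\]
Write $\kappa'a=n(x)a(Y(\kappa'))\kappa''$ with $\kappa''\in K$.
Then $|W_{\kappa'a\phi_1}(y)|=|W_{\kappa''\phi_1}(yY(\kappa'))|$.
By (F1) and Cauchy-Schwarz, the last integral is $\ll_\phi(Y(\kappa'\kappa)Y(\kappa'))^{1/4}$ on $\Re s=\frac12$.
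By Parseval on $K$, the left side of \eqref{e:Eis} is $\ll_\phi(1+|r|)^C(\int_KY^{1/2})^2$.
Finally $Y(\kappa_\xi)\ll Z(1+Z|\cos\xi|)^{-2}$, so $\int_KY^{1/2}\ll Z^{-1/2}\log(2Z)$.
\end{proof}

We pass from one value of $Z$ to a larger one with the differential equation used by Ratner \cite{Ra}.

\begin{lemma}\label{lem:ODE}
Let $1\le Z_0\le Z$, and let $P\in C_c^\infty(\Gamma_0(q)\bsl G)$ have integral zero. Then
\[
\langle a(1/Z)\Phi_q,P\rangle\ll Z^{-1/2+\epsilon}\Big(\frac Z{Z_0}\Big)^\vartheta
\Big(\|\Phi_q\|_{S^1}+Z_0^{1/2}\|a(1/Z_0)\Phi_q\|_-\Big)\|P\|_{S^2}.
\]
\end{lemma}

\begin{proof}
Decompose by (F3). The constants contribute nothing, and (F2) deals with the tempered part.
Let $\Phi_\pi$, $P_\pi$ be the components in a complementary series $\pi$. Put $\nu=\nu_\pi$, $y=e^{-x}/Z_0$ and
$w(x)=e^{x/2}\langle a(y)\Phi_\pi,P_\pi\rangle$.
Since $X_-a(y)=y\,a(y)X_-$, the relation $\Omega=\nu^2-\frac14$ becomes
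\[
w''(x)-\nu^2w(x)=Z_0^{-1}e^{-x/2}\langle a(y)X_-\Phi_\pi,X_+P_\pi\rangle .
\]
We solve by variation of constants, using $\nu^{-1}\sinh(\nu x)\le xe^{\nu x}$. For $x\ge0$ this gives
\[
w(x)\ll(1+x)e^{\vartheta x}\big(|w(0)|+|w'(0)|+Z_0^{-1}\|\Phi_\pi\|_{S^1}\|P_\pi\|_{S^1}\big).
\]
Now $w'(0)=\langle a(1/Z_0)\Phi_\pi,(\frac12+X_0)P_\pi\rangle$, so
$|w(0)|+|w'(0)|\ll\|a(1/Z_0)\Phi_\pi\|_-\|P_\pi\|_{S^2}$.
Take $x=\log(Z/Z_0)$ and sum over $\pi$ by Cauchy-Schwarz.
\end{proof}

\subsection{An upper bound for the shifted convolution sums}\label{ss:shifted}
Fix real smooth functions $U_0$, $\chi$ supported in $[\frac12,2]$, with $\sum_{M\in2^\Z}U_0(x/M)=1$ and $\int\chi(y)\,dy/y=1$.
Then $U(x)=\int U_0(xy)\chi(y)\,dy/y$ is supported in $[\frac14,4]$, and $\sum_{M\in2^\Z}U(x/M)=1$. For $t\in\R$, put
\[
S_q(M,B,t)=\sum_{0<|b|\le B}\Big|\sum_m\lambda_f(m)\lambda_g(qm+b)\,U\Big(\frac mM\Big)m^{it}\Big| .
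\]

\begin{lemma}\label{lem:shifted}
Let $Q,B\ge1$, and suppose that $Z=QM/B\ge8Q$. Then
\[
\sum_{Q\le q\le2Q}S_q(M,B,t)\ll(1+|t|)^C\Big(1+\frac BQ\Big)^{1/2}M\,Q^{2-3\vartheta/4}Z^{-1/2+\vartheta+\epsilon}.
\]
\end{lemma}

\begin{proof}
By (F1), choose $\phi_1$ with $W_{\phi_1}(y)=U_0(y)y^{1/2-it}$, and a fixed $\phi_2$ with $W_{\phi_2}(y)=y^{1/2}$ on $[\frac14,4]$.
These do not depend on $q$, and the factor allowed by $\ll_\phi$ is $O((1+|t|)^C)$.
For $|b|\le B$ and $\frac12\le y\le2$ we have $|b|y/(qM)\le\frac14$, and hence
\[
\int_0^1\Phi_q\Big(n(x)a\Big(\frac y{qM}\Big)\Big)e(-bx)\,dx
=\frac{y^{1+it}}{M^{1+it}\sqrt q}\sum_m\lambda_f(m)\lambda_g(qm+b)\,U_0\Big(\frac{my}M\Big)m^{it}.
\]
So there is a trigonometric polynomial $D(x)=\sum_{0<|b|\le B}\beta_be(-bx)$, with $|\beta_b|=1$, such that
\[
S_q=M\sqrt q\int_0^\infty\!\!\int_0^1\Phi_q\Big(n(x)a\Big(\frac y{qM}\Big)\Big)D(x)\chi(y)y^{-it}\,\frac{dx\,dy}{y^2}.
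\]

Let $B_q=qM/Z\in[B,2B]$, and fix $\chi_1\in C_c^\infty((-1,1))$ with integral $1$. Define
\[
p\big(n(x)a(y/B_q)\bar n(v)\big)=D(x)\chi(y)y^{-it}\chi_1(v),\qquad
P(\mathsf g)=\sum_{\gamma\in\Gamma_\infty\bsl\Gamma_0(q)}\overline{p(\gamma\mathsf g)},
\]
with $p=0$ elsewhere. Then $P$ is smooth and compactly supported, and has integral zero.
We have $\bar n(v)a(1/Z)=a(1/Z)\bar n(v/Z)$, and $\Phi_q(\mathsf g\bar n(v/Z))-\Phi_q(\mathsf g)\ll_\phi1/Z$.
Unfolding $P$, and using $\int_0^1|D|\ll\sqrt B$, we get
\begin{equation}\label{e:SP}
S_q\ll_\phi M\sqrt Q\,\big(B^{-1}|\langle a(1/Z)\Phi_q,P\rangle|+\sqrt B/Z\big).
\end{equation}

In the coordinates defining $p$, each of $X_\pm$, $X_0$ is a combination of $B_q^{-1}\partial_x$, $\partial_y$ and $\partial_v$,
whose coefficients are fixed smooth functions of $(y,v)$. The measure is $B_qy^{-2}dx\,dy\,dv$.
So $p$ and its derivatives of order at most two have norm $O(B)$ in $L^2(\Gamma_\infty\bsl G)$.
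On the support of $p$ we have $\Im(\mathsf gi)\gg1/B$.
For any $z\in\HH$, the number of $\gamma\in\Gamma_\infty\bsl\Gamma_0(q)$ with $\Im(\gamma z)>Y$ is at most $1+10/(qY)$,
by \cite[Lemma~2.10]{Iw}. Cauchy-Schwarz now gives $\|P\|_{S^2}\ll B(1+B/Q)^{1/2}$.

Take $Z_0=Q^{3/4}$. By Lemma~\ref{lem:density} and Cauchy-Schwarz,
\[
\sum_{Q\le q\le2Q}\Big(\|\Phi_q\|_{S^1}+Z_0^{1/2}\|a(1/Z_0)\Phi_q\|_-\Big)\ll_\phi Q^{3/2+\epsilon}.
\]
By Lemma~\ref{lem:ODE}, the first term of \eqref{e:SP} therefore sums to the stated bound.
The second sums to $O(MQ^2(B/Q)^{1/2}/Z)$, which is smaller.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:OD}}
Insert $\lambda_f(dm)=\sum_{c\mid(d,m)}\mu(c)\lambda_f(d/c)\lambda_f(m/c)$ into \eqref{e:OD}.
Replace $d$, $m$ by $cd$, $cm$, and put $q=ce$. Then
\[
\frac{|\OD(\ell)|}{\sqrt\ell}\le\sum_{dq=\ell}\frac{\tau(d)}{dq}\sum_{c\mid q}\frac1c
\Big|\sum_{b\ne0}\sum_{m\ge1}\frac{\lambda_f(m)\lambda_g(qm+b)\tau(|b|)}m\Psi\Big(1+\frac b{qm};c^2dm\Big)\Big| .
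\]
Split into dyadic ranges $Q_1\le q\le2Q_1$ with $Q_1\le Q$, and insert the partition $U(m/M)$.
Put $Z=\frac18T^{2-5\delta}$ and $B=Q_1M/Z$.
By \eqref{e:Psi1}, \eqref{e:Psi2} and \eqref{e:Vadm}, the terms with $M>T^{2+\delta}$ or $|b|>B$ contribute $O(T^{-A})$.
We may therefore assume that $1\le B\ll Q_1T^{6\delta}$.

Let $0<|b|\le B$ and $M/8\le m\le8M$. By \eqref{e:Psi2} and \eqref{e:Vadm},
\[
(m\partial_m)^l\Big(\frac{\tau(|b|)}m\Psi\Big(1+\frac b{qm};c^2dm\Big)\Big)\ll M^{-1}T^{2+(l+1)\delta}.
\]
By Mellin inversion, on the support of $U(m/M)$ this function equals $\int_\R\psi(t)m^{it}\,dt$, where
$\psi(t)\ll M^{-1}T^{2+(l+1)\delta}(1+|t|)^{-l}$ uniformly in $b,c,d,q$.
We take for $l$ a large absolute constant and apply Lemma~\ref{lem:shifted}.
Each of the $O(\log^2T)$ pairs $(Q_1,M)$ then contributes
\[
\ll\frac{T^{2+C\delta}}{Q_1M}\cdot M\,Q_1^{2-3\vartheta/4}Z^{-1/2+\vartheta}\ll T^{1+2\vartheta+C\delta}Q^{1-3\vartheta/4}.
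\]
This proves the proposition. \qed

\section{Analysis of the mollified moments}\label{s:moll}

In this section $\cF=\{f_1,f_2,f_3\}$ is a set of three distinct forms.
We use Theorem~\ref{thm:second}, whose proof in \S\ref{ss:pfsecond} rests only on \S\ref{s:first} and \S\ref{s:OD}.

\subsection{Hecke polynomials}
A \emph{Hecke polynomial of length $N$} is a sum $P=\sum_{n\le N}c(n)\lambda(n)/\sqrt n$,
with real coefficients $c(n)\ll T^\epsilon$ and $N\le T^C$.
By the Hecke relations, a product of Hecke polynomials is a Hecke polynomial, and the lengths multiply.

We write $\E$ for the expectation when the $\lambda(p)$ are independent random variables with the Sato-Tate distribution,
and $\lambda(n)$ is defined by the Hecke relations. Then $\E[\lambda(m)\lambda(n)]=\delta_{m,n}$.
Expectations involving $L_f(s)$ are defined for $\Re s$ large, and elsewhere by meromorphic continuation.
In particular $\E[L_f(s)L_g(w)\lambda(\ell)]=\zeta(1+2s)\zeta(1+2w)Z_\ell(s,w)$.

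\begin{lemma}\label{lem:poly}
Let $P$ be a Hecke polynomial of length $T^\rho$, with $\rho$ fixed, and let $\delta$ be small in terms of $\rho$.
\begin{enumerate}
\item If $\rho<4$ and $P$ is the square of a Hecke polynomial, then $\cA[P]\le\E[P]+o(1)$.
\item If $\rho\le\frac32$, then $\cA[L_gP]=2\Res_{w=0}w^{-1}H_g(w)\E[L_g(w)P]+o(1)$.
\item If $\rho<\frac{40}{47}$, then $\cA[L_fL_gP]=4\Res_{s=0}\Res_{w=0}(sw)^{-1}H_{f,g}(s,w)\E[L_f(s)L_g(w)P]+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
For (1), use \eqref{e:Kuz} with $m=1$. The Kloosterman sums contribute $O(T^{-A})$ by Lemma~\ref{lem:Bessel},
and the continuous spectrum is non-negative.
For (2), use \eqref{e:first}. The sum over $m\ne n$ is $O(T^{-A})$ by \eqref{e:Psi1}.
The continuous spectrum contributes $O(T^{7/4+\epsilon}/H_0)$, since $\int_0^T|L(\frac12+ir,g)|^2dr\ll T^{1+\epsilon}$ by \cite{Go}.
Part (3) follows from Theorem~\ref{thm:second}.
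\end{proof}

\subsection{Construction of the mollifiers}
Put
\[
a=\tfrac25,\qquad b=1-a=\tfrac35,\qquad d=1-2a+3a^2=\tfrac{17}{25}.
\]
Fix $\theta<\frac{10}{47}$, a real function $F\in C_c^\infty((0,\theta))$,
and a non-negative $\varphi\in C_c^\infty((\frac{20}{47},\frac12))$ with integral $1$.
Take $\delta$ small in terms of $\theta$ and $\varphi$, and fix $\Lambda\ge1$.
Implied constants may now depend on all of these. We write
\[
\cL=2\log T,\qquad n_z=n^{-z/\cL},\qquad\widehat F(z)=\int F(x)e^{zx}\,dx,\qquad\Pi(z)=2^{-a}z^{a-2}\widehat F(z).
\]
The function $\widehat\varphi$ is defined like $\widehat F$. Both decay rapidly on vertical lines.

For $f\in\cF$, define $c_f(n)$ by the Euler product
\[
N_f(z)=\sum_{n\ge1}\frac{c_f(n)n_z}{\sqrt n}=\frac1{L_f(z/\cL)}\prod_p\Big(1+\frac{t(p)\lambda(p)p_z}{\sqrt p}\Big),
\qquad t(p)=a(1-p_\Lambda)\sum_{g\in\cF}\lambda_g(p).
\]
The factor $1-p_\Lambda$ damps the resonator at primes $p=T^{o(1)}$, which keeps all the moments below bounded.
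Our mollifiers and mollified values are
\[
M_f=\sum_{n\ge1}\frac{c_f(n)}{\sqrt n}\,\frac1{2\pi i}\int_{(5)}\Pi(z)n_z\,dz,\qquad Y_f=L_fM_f,\qquad S=\sum_{f\in\cF}Y_f .
\]
The integral is real and bounded. Moving the line to the right shows that it vanishes for $n\ge T^{2\theta}$.
Each $c_f(p^l)$ is a polynomial in $\lambda(p)$ with bounded coefficients, of degree at most $l$ and of the parity of $l$,
and it vanishes for $l>5$.
So $c_f(n)$ is a combination of the $\lambda(m)$ with $n/m$ a square, with coefficients $O(n^\epsilon)$.
Thus $M_f$ is a Hecke polynomial of length $T^{2\theta}$.

We also need a short approximation $R$ to $S$. Put
\[
\varrho(n)=\sum_{f\in\cF}2\Res_{w=0}\frac{H_f(w)}w\E[L_f(w)M_f\lambda(n)],\qquad
\Theta(n)=\int_{\log n/\cL}^\infty\varphi(x)\,dx=\frac1{2\pi i}\int_{(5)}\widehat\varphi(s)n_s\frac{ds}s,
\]
\[
R=\sum_n\varrho(n)\Theta(n)\lambda(n),\qquad\Sigma=\sum_n\varrho(n)^2\Theta(n).
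\]
For $|w|=1/\cL$ and $\ell,n\le T$ we have $\E[L_f(w)\lambda(\ell)\lambda(n)]\ll T^\epsilon(\ell,n)/\sqrt{\ell n}$.
Hence $\varrho(n)\ll T^\epsilon/\sqrt n$, and $R$ is a Hecke polynomial of length $T^\rho$ for some fixed $\rho<1$.

To state the result, let $F_0=F$ and $F_{m+1}(x)=\int_x^\infty F_m$.
Define a linear functional on polynomials in $u,v$ by
\[
\lb u^mv^n\rb=\frac1{\Gamma(d)}\int_0^\infty F_m(x)F_n(x)x^{d-1}\,dx .
\]
With $\sigma=u+v$, put
\begin{align*}
I_0&=\lb\,\sigma(1+bu-av)(1+bv-au)\,\rb,\\
I_1&=\tfrac13\lb\,(1+b\sigma)^3-b(u^3+v^3)\,\rb,\\
I_*&=\frac1{3\Gamma(d)}\iint\varphi(\nu)(1-\nu+x)^3F(x)^2x^{d-1}\,dx\,d\nu .
\end{align*}
Finally, write $\Lim$ for $\lim_{\Lambda\to\infty}(\Lambda/2)^{-3a^2}\lim_{T\to\infty}$.

\begin{proposition}\label{prop:moll}
For distinct $f,g\in\cF$,
\begin{equation}\label{e:lims}
\Lim\cA[Y_fY_g]=I_0,\qquad\Lim\cA[Y_f^2]=I_1,\qquad\Lim\Sigma=3I_1+6I_0-3I_* .
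\end{equation}
For fixed $\Lambda$ the limits as $T\to\infty$ do not depend on $\cF$, and
\begin{equation}\label{e:R}
\cA[2SR-R^2]\ge\Sigma+o(1),\qquad\cA[R^4]\le c_1+o(1),
\end{equation}
where $c_1$ depends only on $F$, $\varphi$ and $\Lambda$.
\end{proposition}

\subsection{Factorization of the Euler products}
Let $\cY_f(\alpha,z,s)$ be the result of expanding $L_f(\alpha/\cL)N_f(z)$ in the basis $\lambda(n)$
and then replacing each $\lambda(n)$ by $n_s\lambda(n)$. For $g_1,\dots,g_m\in\cF$ we consider
\[
E=\E\prod_{l=1}^m\cY_{g_l}(\alpha_l,z_l,s_l)
\]
in the region $\Re\alpha_l\ge-2$, $\Re z_l\ge5$, and in three cases:
\[
\text{(i) }m=2,\ s_1=s_2=0;\qquad\text{(ii) }m=2,\ s_1=0,\ \Re s_2\ge5;\qquad\text{(iii) }m=4,\ \text{all }\Re s_l\ge5 .
\]

\begin{lemma}\label{lem:Euler}
Let $T$ be large. In this region, $E$ is the product of the functions $\zeta(1+2\alpha_l/\cL)$,
of $L(1+(\alpha_1+\alpha_2)/\cL,g_1\times g_2)$ in case {\rm(i)}, and of a holomorphic function which is bounded for each $T$.

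Suppose also that $|\alpha_1|=2$ and $|\alpha_l|=1$ for $l\ge2$.
Then $E\ll\prod_l(1+|z_l|+|s_l|)^C$ uniformly in $T$.
As $T\to\infty$, $E$ tends to a limit which depends on the $g_l$ only through which of them coincide.
For $m=2$, write the two triples as $(\alpha,z,0)$ and $(\beta,w,s)$, and put $\iota=1$ if $g_1=g_2$ and $\iota=0$ otherwise.
Then the limit is
\begin{equation}\label{e:limit}
\frac{(2z)^a(2w)^a(z+\alpha)^b(w+\beta)^b}{4\alpha\beta}\cdot
\frac{(s+\beta+z)^{\iota-a}(s+\alpha+w)^{\iota-a}}{(s+\alpha+\beta)^\iota(s+z+w)^{d-1+\iota}}\cdot C_\Lambda,
\end{equation}
where
\begin{multline*}
C_\Lambda=\frac{(\Lambda+\alpha+z)^a(\Lambda+\beta+w)^a}{(\Lambda+2z)^a(\Lambda+2w)^a}\\
\times\frac{(\Lambda+s+\beta+z)^a(\Lambda+s+\alpha+w)^a(\Lambda+s+z+w)^{6a^2-2a}}{(2\Lambda+s+z+w)^{3a^2}} .
\end{multline*}
\end{lemma}

\begin{proof}
When all real parts are large, $E=\prod_pE_p$ by independence.
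Expand the local factor of $\cY_f(\alpha,z,s)$ in powers of $p^{-1/2}$.
The coefficient of $p^{-1/2}$ is $b_1p_s\lambda(p)$, and the coefficient of $p^{-1}$ has expectation $b_0$, where
\begin{align*}
b_1&=\lambda_f(p)p_\alpha+(t(p)-\lambda_f(p))p_z,\\
b_0&=p_{2\alpha}+\lambda_f(p)(t(p)-\lambda_f(p))p_{\alpha+z}+\big(\lambda_f(p)^2-1-\lambda_f(p)t(p)\big)p_{2z}.
\end{align*}
By Deligne's bound, throughout the region,
\[
E_p=1+\frac{Q_p}p+O(p^{-5/4}),\qquad Q_p=\sum_lb_0^{(l)}+\sum_{l<l'}b_1^{(l)}b_1^{(l')}p_{s_l+s_{l'}} .
\]
If $p_\Lambda$ and all $p_{\alpha_l}$, $p_{z_l}$, $p_{s_l}$ are replaced by $1$, then each local factor becomes $1$,
so $E_p=1$ and $Q_p=0$.
Hence $\prod_pE_pe^{-Q_p/p}$ is holomorphic and bounded, and by dominated convergence it tends to $1$ as $T\to\infty$.

Write $Q_p=\sum_\mu c_\mu(p)p_\mu$, where $\mu$ runs over finitely many linear forms in the variables and $\Lambda$.
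Each $c_\mu(p)$ is a fixed linear combination of $1$ and the products $\lambda_f(p)\lambda_g(p)$, and $\sum_\mu c_\mu(p)=0$.
Let $\bar c_\mu$ be obtained from $c_\mu(p)$ by replacing $\lambda_f(p)\lambda_g(p)$ by $1$ if $f=g$ and by $0$ otherwise.
At $s=1$, the function $L(s,f\times g)$ has a simple pole if $f=g$, and is holomorphic and non-zero otherwise. Therefore
\begin{equation}\label{e:primes}
\sum_p\frac{c_\mu(p)p_\mu}p=\bar c_\mu\log\frac\cL\mu+\psi_\mu\Big(\frac\mu\cL\Big),
\end{equation}
with $\psi_\mu$ holomorphic near $0$. By linearity, $\sum_\mu\bar c_\mu=0$ and $\sum_\mu\psi_\mu(0)=0$.

Every $\mu$ has real part at least $1$, apart from the forms $2\alpha_l$ and, in case (i), $\alpha_1+\alpha_2$.
These have coefficients $1$ and $\lambda_{g_1}(p)\lambda_{g_2}(p)$ respectively, which proves the first assertion.
On the given circles they satisfy $1\le|\mu|\le4$, and the exponential of \eqref{e:primes} is $O(\cL^{\bar c_\mu})$.
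For the other forms, splitting at $\log p=\cL/|\mu|$ gives $\sum_p|p_\mu-p_1|/p\ll\log(2+|\mu|)$.
So for them the exponential of \eqref{e:primes} is $O(\cL^{\bar c_\mu}(2+|\mu|)^C)$.
This proves the uniform bound, and \eqref{e:primes} shows that $E\to\prod_\mu\mu^{-\bar c_\mu}$.

For $m=2$ it remains to list the $\bar c_\mu$. Under the replacement above, $b_0$ becomes
\[
p_{2\alpha}-(b+ap_\Lambda)p_{\alpha+z}-a(1-p_\Lambda)p_{2z},
\]
and $b_1^{(1)}b_1^{(2)}$ becomes
\[
\iota p_{\alpha+\beta}+(a-\iota-ap_\Lambda)(p_{\alpha+w}+p_{\beta+z})+\big(3a^2(1-p_\Lambda)^2-2a(1-p_\Lambda)+\iota\big)p_{z+w}.
\]
Reading off the exponents gives \eqref{e:limit}.
\end{proof}

\subsection{Proof of Proposition~\ref{prop:moll}}
The polynomial $M_fR$ has length at most $T^{3/2}$, so Lemma~\ref{lem:poly}(2) gives $\cA[SR]=\Sigma+o(1)$.
Since $0\le\Theta\le1$, Lemma~\ref{lem:poly}(1) gives $\cA[R^2]\le\Sigma+o(1)$. It also gives $\cA[R^4]\le\E[R^4]+o(1)$.
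By definition,
\begin{equation}\label{e:Rint}
R=\sum_{f\in\cF}\frac2{(2\pi i)^3}\oint\iint\frac{H_f(\alpha/\cL)}\alpha\,\Pi(z)\,\frac{\widehat\varphi(s)}s\,\cY_f(\alpha,z,s)\,dz\,ds\,d\alpha,
\end{equation}
where $|\alpha|=1$ or $2$, and $z$, $s$ lie on vertical lines far to the right.
Here and below we take expectations on these lines, and then move them to real part $5$ by Lemma~\ref{lem:Euler}.
By Stirling's formula, $H_f(\alpha/\cL)\to e^\alpha$ and $H_{f,g}(\alpha/\cL,\beta/\cL)\to e^{\alpha+\beta}$,
uniformly for bounded $\alpha$, $\beta$.
So case (iii) of Lemma~\ref{lem:Euler} and dominated convergence show that $\E[R^4]$ has a finite limit, independent of $\cF$.
This proves \eqref{e:R}.

We express $\cA[Y_fY_g]$ by Lemma~\ref{lem:poly}(3), and write the iterated residue as an integral over $|\alpha|=2$, $|\beta|=1$.
This leads to case (i) of Lemma~\ref{lem:Euler}. In the same way,
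\[
\Sigma=\sum_{f\in\cF}2\Res_{w=0}w^{-1}H_f(w)\E[L_f(w)M_fR]
\]
and \eqref{e:Rint} lead to case (ii).
Let $T\to\infty$ and then $\Lambda\to\infty$.
The function $(\Lambda/2)^{-3a^2}C_\Lambda$ tends to $1$, and is polynomially bounded in $z,w,s$ uniformly in $\Lambda$.
So dominated convergence applies to both limits. With $u=1/z$ and $v=1/w$, put
\begin{multline*}
J_\iota(\alpha,\beta,s)=\frac1{(2\pi i)^2}\int_{(5)}\int_{(5)}\widehat F(z)\widehat F(w)(uv)^{1-\iota}(1+\alpha u)^b(1+\beta v)^b\\
\times\frac{(1+(s+\beta)u)^{\iota-a}(1+(s+\alpha)v)^{\iota-a}}{(s+z+w)^{d-1+\iota}}\,dz\,dw .
\end{multline*}
Then \eqref{e:limit} gives, with $\iota=1$ if $f=g$ and $\iota=0$ otherwise,
\begin{align}
\Lim\cA[Y_fY_g]&=\Res_{\alpha=0}\Res_{\beta=0}\frac{e^{\alpha+\beta}}{\alpha^2\beta^2}\,
\frac{J_\iota(\alpha,\beta,0)}{(\alpha+\beta)^\iota},\label{e:YY}\\
\Lim\Sigma&=\sum_{f,g\in\cF}\Res_{\alpha=0}\Res_{\beta=0}\frac{e^{\alpha+\beta}}{\alpha^2\beta^2}\,
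\frac1{2\pi i}\int_{(5)}\frac{\widehat\varphi(s)J_\iota(\alpha,\beta,s)}{s(s+\alpha+\beta)^\iota}\,ds .\label{e:Sigma}
\end{align}

We evaluate these with two identities.
The gamma integral for $(s+z+w)^{-d}$ and Laplace inversion give
\begin{equation}\label{e:Laplace}
\frac1{(2\pi i)^2}\iint\frac{\widehat F(z)\widehat F(w)u^mv^n}{(s+z+w)^d}\,dz\,dw
=\frac1{\Gamma(d)}\int_0^\infty F_m(x)F_n(x)e^{-sx}x^{d-1}\,dx .
\end{equation}
For a convergent power series we have
\begin{equation}\label{e:res}
\Res_{\alpha=0}\Res_{\beta=0}\frac{\sum c_{mn}\alpha^m\beta^n}{\alpha^2\beta^2(\alpha+\beta)}=c_{21}-c_{30}.
\end{equation}

Let $\iota=0$ in \eqref{e:YY}. We have $uv(z+w)=\sigma$, and the coefficient of $\alpha\beta$ in
\[
e^{\alpha+\beta}(1+\alpha u)^b(1+\alpha v)^{-a}(1+\beta v)^b(1+\beta u)^{-a}
\]
is $(1+bu-av)(1+bv-au)$. By \eqref{e:Laplace} the result is $I_0$.

Let $\iota=1$. We apply \eqref{e:res} to $\phi(\alpha)\phi(\beta)$, where $\phi(\alpha)=e^\alpha(1+\alpha u)^b(1+\alpha v)^b$.
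If $\log\phi=\sum_{n\ge1}k_n\alpha^n/n$, then $c_{21}-c_{30}=\frac13(k_1^3-k_3)$.
Here $k_1=1+b\sigma$ and $k_3=b(u^3+v^3)$, so the result is $I_1$.

For \eqref{e:Sigma}, move $z$ and $w$ to real part $5+\max(0,-\Re s)$.
This shows that $J_\iota$ is entire in $s$, and is $O((1+|s|)^Ce^{2\theta|\Re s|})$ for $\Re s\le5$.
The support of $\varphi$ lies to the right of $\frac{20}{47}>2\theta$, so we may move the $s$ line to $-\infty$.
The pole at $s=0$ reproduces \eqref{e:YY}, and the nine pairs $(f,g)$ give $3I_1+6I_0$.
For the three pairs with $\iota=1$ there is also a pole at $s=-\alpha-\beta$. By \eqref{e:Laplace}, it is evaluated by applying
\eqref{e:res} to
\[
-e^{(1-\nu+x)(\alpha+\beta)}(1-\alpha^2u^2)^b(1-\beta^2v^2)^b,
\]
replacing $u^mv^n$ by $F_m(x)F_n(x)$, and integrating against $\varphi(\nu)x^{d-1}\,dx\,d\nu/\Gamma(d)$.
The terms in $u^2$ cancel in $c_{21}-c_{30}$, leaving $-\frac13(1-\nu+x)^3$.
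So each of these poles contributes $-I_*$. This proves \eqref{e:lims}. \qed

\section{Proof of theorems}\label{s:proofs}

\subsection{Proof of Theorem~\ref{thm:second}}\label{ss:pfsecond}
Divide \eqref{e:second} by $H_0\asymp T^{2-\delta}$.
By Proposition~\ref{prop:OD}, the terms $\OD(\ell)$ contribute
\[
\ll T^{-1+2\vartheta+C\delta}Q^{1-3\vartheta/4}=T^{C\delta}\,T^{-200/256}Q^{235/256}.
\]
The error in \eqref{e:M1} contributes $O(Q^{1/4}T^{-1/2+\epsilon})$.

It remains to remove the continuous spectrum, on which $L_f=|L(\frac12+ir,f)|^2$.
The second and sixth moments of $|L(\frac12+ir,f)|$ over $[0,T]$ are $O(T^{1+\epsilon})$ and $O(T^{2+\epsilon})$,
by Good \cite{Go} and Jutila \cite[Chapter~4]{Ju}. So the fourth moment is $O(T^{3/2+\epsilon})$.
Hence the continuous part of $\cK(\lambda(\ell)L_fL_g;h)$ is $O(T^{3/2+\epsilon})$,
and it contributes $O(Q^{1/2}T^{-1/2+2\delta})$ in all. \qed

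\subsection{Proof of Theorem~\ref{thm:main}}\label{ss:final}
We first show that $\theta$, $F$ and $\varphi$ can be chosen so that
\begin{equation}\label{e:key}
2I_0-I_1-\tfrac13I_*>0 .
\end{equation}
The left side is continuous under bounded pointwise convergence of $F$ and weak convergence of $\varphi$.
So it is enough to check \eqref{e:key} in the limiting case where $\theta=\frac{10}{47}$,
$F$ is the indicator function of $(0,\theta)$, and $\varphi$ is the unit mass at $\frac12$.

Since $a+b=1$, we have $(1+bu-av)(1+bv-au)=1+(b-a)\sigma+uv-ab\sigma^2$.
Also $u^3+v^3=\sigma^3-3uv\sigma$. With $a=\frac25$ this gives
\[
2I_0-I_1=\lb-\tfrac13+\tfrac75\sigma+\tfrac1{25}\sigma^2+\tfrac75uv\sigma-\tfrac{44}{125}\sigma^3\rb .
\]
Put $y=\theta-x$, so that $F_m(x)=y^m/m!$ on $(0,\theta)$.
In the integrand, $\sigma$, $\sigma^2$, $uv\sigma$, $\sigma^3$ become $2y$, $3y^2$, $y^3$, $\frac{10}3y^3$ respectively.
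Thus the left side of \eqref{e:key} is $\theta^d/\Gamma(d+1)$ times the mean of
\[
-\tfrac13+\tfrac{14}5y+\tfrac3{25}y^2+\tfrac{17}{75}y^3-\tfrac19\big(\tfrac12+x\big)^3
\]
for the probability density on $(0,\theta)$ proportional to $x^{d-1}$.
As $d=\frac{17}{25}$, the means of $(x/\theta)^n$ for $n=1,2,3$ are $\frac{17}{42}$, $\frac{17}{67}$, $\frac{17}{92}$.
Those of $(y/\theta)^n$ are $\frac{25}{42}$, $\frac{625}{1407}$, $\frac{15625}{43148}$. So the mean equals
\[
-\frac{25}{72}+\frac{823}{504}\,\theta+\frac{31}{2814}\,\theta^2+\Big(\frac{10625}{129444}-\frac{17}{828}\Big)\theta^3 .
\]
The last two terms are positive. At $\theta=\frac{10}{47}$ the first two add up to $\frac{8230-8225}{23688}>0$.
This proves \eqref{e:key}.

Fix such $\theta$, $F$, $\varphi$, and then $\delta$.
Let $\cN$ be the set of $u_j$ at which all three central values are non-zero, and put
\[
D=3\sum_{f\in\cF}Y_f^2-S^2=(Y_{f_1}-Y_{f_2})^2+(Y_{f_2}-Y_{f_3})^2+(Y_{f_3}-Y_{f_1})^2\ge0 .
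\]
Outside $\cN$ one of the $Y_f$ vanishes, say $Y_{f_3}$.
Then $2D\ge2(Y_{f_1}^2+Y_{f_2}^2)\ge S^2\ge2SR-R^2$. Hence for every $u_j$,
\begin{equation}\label{e:pointwise}
2SR-R^2-2D\le2|SR|\,\mathbf 1_\cN .
\end{equation}
By \eqref{e:lims}, $\Lim\cA[D]=6I_1-6I_0$. So by \eqref{e:key},
\[
\Lim\big(\Sigma-2\cA[D]\big)=9\big(2I_0-I_1-\tfrac13I_*\big)>0 .
\]
We may therefore fix $\Lambda$ so large that $\Sigma-2\cA[D]$ tends to a positive limit $c_2$ as $T\to\infty$.
By \eqref{e:R}, \eqref{e:pointwise} and H\"older's inequality,
\[
c_2+o(1)\le2\,\cA[S^2]^{1/2}\,\cA[R^4]^{1/4}\,\cA[\mathbf 1_\cN]^{1/4}.
\]
By Proposition~\ref{prop:moll}, $\cA[S^2]$ and $\cA[R^4]$ are bounded, and none of the limiting constants depends on $\cF$.
Thus there is an absolute constant $c_3>0$ such that, for all large $T$,
\begin{equation}\label{e:weighted}
\sum_{u_j\in\cN}\omega_jh(r_j)\ge c_3T\Delta .
\end{equation}

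Finally we remove the weights. Let $X$ be large, and integrate \eqref{e:weighted} over $X/4\le T\le X/2$ against $dT/\Delta$.
The integral of $h(r)$ is $O(1)$ for $0<r\le X$, and is $O(r^{-A})$ for $r>X$. Hence, by Cauchy-Schwarz and \eqref{e:Luo},
\[
X^2\ll\sum_{u_j\in\cN,\ r_j\le X}\omega_j\ll X\cdot\#\{u_j\in\cN:r_j\le X\}^{1/2},
\]
with absolute implied constants. This proves the theorem. \qed

\begin{remark}\label{rem:tilt}
Proposition~\ref{prop:moll} also holds with $a=0$, $b=d=1$, which gives the usual mollifier.
In that case $I_0=(\int F(x)(1+x)\,dx)^2$ and $I_1=I_0+\frac13\int F^2$.
The supremum of $I_0/I_1$ is then $1-(1+\theta)^{-3}$, the proportion found in \cite{So1} and \cite{WW}.
Even the weaker inequality $2I_0>I_1$ would require $\theta>2^{1/3}-1=0.259\ldots$,
whereas taking $\vartheta=0$ in \S\ref{s:OD} only allows $\theta<\frac14$.
\end{remark}

\end{document}
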